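\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=28mm]{geometry}
\newtheorem{satz}{Theorem}
\newtheorem{lemma}[satz]{Lemma}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}\newcommand{\cW}{\mathcal W}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}\newcommand{\bH}{\bar H}
\newcommand{\dd}{{\rm d}}\newcommand{\E}{{\rm e}}\newcommand{\I}{{\rm i}}
\newcommand{\dk}{\frac{\dd k}{(2\pi)^d}}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\veps}{\varepsilon}

\begin{document}

\title[The Bogoliubov spectrum in the thermodynamic limit]{The Bogoliubov Spectrum of Weakly Interacting Lattice Bosons in the Thermodynamic Limit}
\author{Claude}
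\date{Autonomous unpublished manuscript}

\begin{abstract}
Bogoliubov's dispersion relation is derived for the ground state of bosons on $\bZ^d$, $d\ge3$, with the thermodynamic limit taken at fixed coupling. The model is the Bose--Hubbard model with an interaction that saturates at large occupation numbers. For weak coupling and all chemical potentials outside a set of small measure, the one-particle spectral weight at momentum $k$ is concentrated at Bogoliubov's energy, with a relative error that is small uniformly in $k\neq0$. In particular, sound waves of arbitrarily large wavelength have the predicted velocity. The proof combines two bounds. An infrared bound with the sharp constant is obtained by adding a random walk with Cauchy-distributed velocity to the world-line representation. The opposite bound follows from a sum rule on tilted space-time planes. No reflection positivity and no multiscale expansion is used.
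\end{abstract}

\maketitle

\section{Introduction}

Bogoliubov's theory \cite{Bog} makes two predictions for a weakly interacting Bose gas at low temperature: there is a condensate, and its elementary excitations are sound waves, with energy $E(k)\approx c|k|$ at small momentum $k$. Salmhofer \cite{Sal} relates the functional integral for lattice bosons to an ensemble of interacting random walks, and asks how a linear spectrum can emerge from walks whose kinetic energy is quadratic. He observes that Bogoliubov's $E(k)$ itself generates a stochastic process, with long jumps, and leaves open what role this process has in the interacting system.

Condensation in the thermodynamic limit has recently been proven for the dilute hard-sphere gas \cite{OA1,OA2}, together with the momentum distribution on the scale of the inverse healing length \cite{OA3}. These are static statements. The excitation spectrum is known in limits in which the volume is tied to the coupling: the mean-field limit \cite{Sei}, its extension to slowly growing volumes \cite{DN}, and the Gross--Pitaevskii limit \cite{BBCS}. The same restriction applies to the derivations of sound waves in \cite{DFPP,PPS}. In these limits the small momenta are cut off. At fixed coupling, $k\to0$ is the region where the terms of perturbation theory are infrared divergent. It has been treated order by order \cite{GN,Ben}, and it is the goal of the constructive programme \cite{BFKT}; see \cite{DP} for corrections to the dispersion relation and \cite{CDZ} for the conjectures. Sum rules give upper bounds on excitation energies \cite{Str}. For reflection positive spin systems they also lead to linear bounds from both sides \cite{Koma}, but bosons at general density are not reflection positive.

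In this paper I prove Bogoliubov's dispersion relation for the spectral function of the infinite system, at fixed weak coupling and for all momenta at once. The relative error tends to zero with the coupling, uniformly as $k\to0$. There are two restrictions: the on-site interaction is cut off at occupation numbers that are an arbitrarily large multiple of the mean, and a small set of chemical potentials is excluded. The result locates the spectral weight. It does not exclude spectrum of small weight elsewhere.

The idea is as follows. The spectral weight of the phase of the field at momentum $k$ defines a distribution of $\theta=\omega/E(k)$, where $\omega$ is the excitation energy. I show that the averages of $\theta^{-1}$ and of a truncation of $\theta^2$ are both at most one, up to small errors. This forces $\theta\approx1$.

For the first bound, a creation operator is represented by one additional world line. The fluctuations of the phase are then bounded by the intersections of two such lines, whose law can be chosen freely. The best choice has a Cauchy-distributed velocity, so that the mean density of the line at distance $t$ in time is the kernel of $\E^{-tc|k|}$. This is the long-wavelength form of the process found in \cite{Sal}, and it gives exactly Bogoliubov's constant. Averaging a likelihood ratio over paths before taking its second moment is a known method \cite{BPP,AMMSS,GS}, and it underlies the condensation proofs \cite{OA1,OA2}. What is added here is its use in space-time, as a sharp inequality for a covariance.

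For the second bound, the response function is summed over a plane that is tilted in time but stays outside the light cone. The result is a positive definite function of time, so its long-time average is at most its initial value, which can be computed. Light cones for bounded perturbations of harmonic lattices are due to \cite{NRSS}, following \cite{LR}; here the velocity must stay bounded in the classical limit. Combining causality with positivity is a familiar device in the theory of dispersion relations, see e.g.\ \cite{CMM}.

\section{Bosons on a Lattice}

\subsection{Kinematics and Hamiltonian}
Let $d\ge3$ and $\Lambda=\bZ^d/L\bZ^d$. On the bosonic Fock space $\cF$ over $\ell^2(\Lambda)$, with annihilation operators $a_x$, set
\[
n_x=a_x^*a_x,\qquad N=\sum_x n_x,\qquad q_x=\frac{a_x+a_x^*}{\sqrt2},\qquad p_x=\frac{\I(a_x^*-a_x)}{\sqrt2}\;.
\]
Write $a^*(f)=\sum_xf(x)a_x^*$, similarly $p(f)$, and $\hat f(k)=\sum_x\E^{-\I k\cdot x}f(x)$ for $k\in[-\pi,\pi]^d$. The kinetic term is $\cE=-\Delta$, with symbol $\cE(k)=2\sum_j(1-\cos k_j)$. The notation $y\sim x$ means that $y$ is a neighbour of $x$.

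Fix an interval $I=[\mu_1,\mu_2]\subset(0,\infty)$ and any $K>\mu_2+2d$. Let $W$ be a smooth function on $[0,\infty)$ with $0\le W'\le1$, $W(u)=u$ for $u\le K$, and $W(u)=W_\infty$ for large $u$. For $U>0$, $\mu\in I$ and $0<h\le1$, the Hamiltonian is
\begin{equation}\label{Ham}
H=\sum_x\big[a_x^*(\cE a)_x+V(n_x)-\mu n_x-h(a_x+a_x^*)\big],\qquad V(n)=\sum_{j=0}^{n-1}W(Uj)\;.
\end{equation}
Thus $V(n)=\frac U2n(n-1)$ for $n\le K/U$. The field $h$ only serves to select the phase of the condensate, and will be removed. Bogoliubov's values for the density, the excitation energy and the velocity of sound are
\[
\rho=\frac\mu U,\qquad E(k)=\sqrt{M^q(k)M^p(k)},\qquad c=\sqrt{2\mu},
\]
where $M^q(k)=\cE(k)$ and $M^p(k)=\cE(k)+2\mu$.

Throughout, $U$ is small. Constants $C$ depend only on $d$, $I$ and $W$, unless stated otherwise. The symbol $o(1)$ denotes a quantity that vanishes as $U\to0$, uniformly in $\mu$, in $h$, in $L\ge L_0(U,h)$, and in all site, time and momentum variables.

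\subsection{The ground state in finite volume}
Since $V(n)-W_\infty n$ is bounded, $H$ is a bounded perturbation of a quadratic Hamiltonian with compact resolvent. Its off-diagonal matrix elements in the occupation basis are nonpositive and connect all configurations. Hence it has a unique normalized ground state $\Psi>0$, which is invariant under the lattice symmetries. Let $E_0$ be its energy, $\bH=H-E_0$, $\ex{\cdot}=\ex{\Psi,\cdot\,\Psi}$ and $m=\ex{a_0}>0$. The vector $\Psi$ lies in the domain of every power of $N$, and the time evolution $A(t)=\E^{\I tH}A\E^{-\I tH}$ preserves these domains. The equation of motion is
\begin{equation}\label{eom}
\I\dot a_x=(\cE a)_x+(W(Un_x)-\mu)a_x-h\;.
\end{equation}

\begin{lemma}\label{local}
There is $\alpha\in(0,\frac12)$ such that for all sites $y,z$ and all $j\ge1$:
\begin{enumerate}
\item[(a)] $n_y\le C(\rho+\bH)$ and $(\rho+n_y)\,1(n_z\le\alpha\rho)\le C(1+\bH)$ as quadratic forms;
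\item[(b)] $\ex{|n_y/\rho-1|^j}=o(1)$, and $\|(a_y-a_z)\Psi\|=o(1)\sqrt\rho$ if $y\sim z$;
\item[(c)] $\|1(n_z\le\alpha\rho)\Psi\|=o(1)/\rho$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{localapp}.

\subsection{Spectral measures in infinite volume}
A \emph{ground state of the infinite system} is a limit of $m$, $\ex{n_0}$ and the functions $\ex{A_x(t)A_0}$, $A\in\{q,p\}$, taken along subsequences as first $L\to\infty$ and then $h\to0$, at fixed $U$ and $\mu$. Such limits exist, because $\|A_0\Psi\|+\|\bH A_0\Psi\|\le C\sqrt\rho$ by \eqref{eom}. In the limit,
\[
\ex{A_x(t)A_0}=\int\E^{\I k\cdot x-\I\omega t}\,S^A(\dd\omega,\dd k)\;,
\]
where $S^A$ is the joint spectral measure of energy $\omega\ge0$ and momentum $k$ in the state created by $A_0$. The time derivative of the response function,
\[
R^A(t,x)=\I\,\partial_t\ex{[A_x(t),A_0]}\;,
\]
is the Fourier transform of the symmetrization of $2\omega S^A$, hence positive definite on $\bR\times\bZ^d$. By Lemma \ref{cone} below, it is summable in $x$. Therefore there is a unique finite measure $\nu^A_k$ on $\bR_+=[0,\infty)$ for \emph{every} $k$, weakly continuous in $k$, with
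\begin{equation}\label{nudef}
\hat R^A(t,k)=\int\cos(\omega t)\,\nu_k^A(\dd\omega),\qquad 2\omega\,S^A(\dd\omega,\dd k)=\nu^A_k(\dd\omega)\,\dk\;.
\end{equation}
The sum $\nu^q_k+\nu^p_k$ equals the sum of the corresponding measures for $a$ and $a^*$, so it is the energy-weighted one-particle spectral function. In Bogoliubov's approximation, $\nu^A_k=M^A(k)\,\delta_{E(k)}$.

\section{Main Results}

\begin{satz}\label{main}
For every $\veps>0$ there is $U_0>0$ with the following property. For $0<U<U_0$ there is a set $I_U\subset I$ with $|I\setminus I_U|\le\veps$ such that for $\mu\in I_U$, for every ground state of the infinite system, for $A\in\{q,p\}$ and for all $k\ne0$,
\begin{equation}\label{mainbound}
\int\left(\frac{\omega^2-E(k)^2}{\omega^2+E(k)^2}\right)^{2}\nu^A_k(\dd\omega)\le\veps,
\qquad
\big|\nu^A_k(\bR_+)-M^A(k)\big|\le\veps\;.
\end{equation}
\end{satz}

The point is that $U_0$ does not depend on $k$. Since $M^p\ge2\mu$, two consequences are immediate. First, for every $k\neq0$ the energy-momentum spectrum contains a point $(\omega,k)$ with $|\omega/E(k)-1|\le C\sqrt\veps$. Second,
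\[
\big|\hat R^p(t,k)-M^p(k)\cos(E(k)t)\big|\le C\sqrt\veps\,\big(1+E(k)|t|\big)
\]
for all $k\neq0$ and $t$. Thus a sound wave of any wavelength oscillates with Bogoliubov's frequency for a number of periods that diverges as $U\to0$.

The factor $\omega$ in \eqref{nudef} could hide slow modes. The next theorem removes it. Let $S_0(\dd k)=\frac{M^p(k)}{2E(k)}\dk$ be Bogoliubov's distribution of phase fluctuations, whose density diverges like $c/2|k|$.

\begin{satz}\label{unweighted}
In Theorem \ref{main}, $U_0$ can be chosen such that, in addition, for some $\varkappa_0(\veps)>0$ and all balls $B=\{|k|\le\varkappa\}$ with $0<\varkappa\le\varkappa_0$,
\[
\big|S^p(\bR_+\times B)-S_0(B)\big|\le\veps S_0(B),\qquad
S^p\big(k\in B,\ |\omega-E(k)|\ge\veps E(k)\big)\le\veps S_0(B)\;.
\]
\end{satz}

Both theorems are deduced in Section \ref{finalsec} from the following two bounds. Fix $f\in C_c^\infty(\bR^d)$ with $f\ge0$ and $\int f=1$. Let $f_\ell(x)=\ell^{-d}f(x/\ell)$ on $\bZ^d$, and
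\[
\cN_\ell=\int|\hat f_\ell(k)|^2\,\frac{\mu}{E(k)}\,\dk\;.
\]
As $\ell\to\infty$, $\cN_\ell$ is of order $\ell^{1-d}$, and the integral concentrates at $k=0$.

\begin{satz}[Infrared bound]\label{IR}
For all $\mu\in I$, $m^2=(1+o(1))\rho$. For every $\delta>0$ there are $U_0$ and $\ell_0$ such that for $U<U_0$, $\ell\ge\ell_0$, all $\mu\in I$ and every ground state of the infinite system,
\[
\int|\hat f_\ell(k)|^2\,S^p(\dd\omega,\dd k)\le(1+\delta)\,\cN_\ell\;.
\]
\end{satz}

\begin{satz}[Velocity bound]\label{vel}
There are $s_0>0$ and sets $I_U\subset I$ with $|I\setminus I_U|=o(1)$ such that for $\mu\in I_U$, every ground state of the infinite system, and $0<|k|\le s\le s_0$,
\[
\int\frac{\omega^2}{|k|^2+s^2\omega^2}\,\nu^p_k(\dd\omega)\le2\mu c^2+C\Big(s^2+\frac{|k|}{s^3}\Big)+\frac{o(1)}{s^2}\;.
\]
\end{satz}

Theorem \ref{IR} is proven in Sections \ref{RWsec} and \ref{IRsec}, and Theorem \ref{vel} in Section \ref{velsec}. The set $I_U$ consists of those $\mu$ at which the compressibility is not noticeably larger than its classical value $1/U$.

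\section{The Random-Walk Representation}\label{RWsec}

In this section $\Lambda$ is finite and $h>0$.

\subsection{Histories}
A configuration is an element $\eta\in\mathbb N_0^\Lambda$, and a site $x$ also denotes the configuration with one particle at $x$. Identify a vector $\psi$ with its coefficients $\psi(\eta)$ in the basis obtained by applying $\prod_x(a_x^*)^{\eta_x}$ to the vacuum. Then
\[
\|\psi\|^2=\sum_\eta\eta!\,|\psi(\eta)|^2,\qquad(a_x^*\psi)(\eta)=\psi(\eta-x)\;,
\]
where $\eta!=\prod_x\eta_x!$. The matrix of $-\bH$ has the diagonal part $-D(\eta)$, with
\[
D(\eta)=\sum_x\big[V(\eta_x)+(2d-\mu)\eta_x\big]-E_0\;.
\]
Its off-diagonal entries describe three kinds of \emph{events}. A jump from $x$ to a neighbour has weight $\eta_x$, a death at $x$ has weight $h\eta_x$, and a birth has weight $h$.

A \emph{history} $\sigma=(\eta(t))_{-T\le t\le0}$ consists of an initial configuration and finitely many events. Its weight $w(\sigma)$ is the product of the weights of the events and of $\exp(-\int D(\eta(t))\dd t)$. Let $\dd\sigma$ denote the sum over the discrete data and Lebesgue measure on the event times. Expanding $\E^{-T\bH}$ in the off-diagonal part shows that
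\[
\Psi(\eta(-T))\;w(\sigma)\;\eta(0)!\,\Psi(\eta(0))\;\dd\sigma
\]
is a probability measure. These measures are consistent in $T$, so they define an expectation $\bE$ for histories on $(-\infty,0]$.

\subsection{One added line}
Choose $\lambda\in(0,1]$ and rates $r_e\ge1$ for the $2d$ unit vectors $e$, and set $|r|=\sum_er_e$. A \emph{line} $\gamma$ to $x$ is the path of one particle that is born at some time $-t$, makes jumps $e_1,\dots,e_j$, and is at $x$ at time $0$. The function
\[
P^r(\gamma)=\lambda\,\E^{-(\lambda+|r|)t}\,r_{e_1}\cdots r_{e_j}
\]
is a probability density on the lines to $x$: read backwards in time, $\gamma$ is a random walk killed at rate $\lambda$. Write $\gamma\subset\sigma$ if $\sigma$ is the sum of $\gamma$ and another history $\sigma-\gamma$, and define
\[
F^r_x(\sigma)=\sum_{\gamma\subset\sigma}P^r(\gamma)\,\frac{w(\sigma-\gamma)}{w(\sigma)}\;,
\]
the sum running over lines to $x$. The ratio depends only on the part of $\sigma$ after the birth of $\gamma$.

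A line can be added to any history, and the result has positive weight. So in $\bE[F^r_x;\eta(0)=\eta]$ one may integrate independently over $\gamma$ and $\sigma-\gamma$. The first integral is $1$. The second is $\eta!\,\Psi(\eta)\Psi(\eta-x)$, because $\E^{-T\bH}\Psi=\Psi$. Hence, for every choice of $r$ and $\lambda$,
\begin{equation}\label{first}
\bE\big[F^r_x\,\big|\,\eta(0)=\eta\big]=\frac{(a_x^*\Psi)(\eta)}{\Psi(\eta)}\;.
\end{equation}

\subsection{Two added lines}
For two sets of rates $r,r'$ define $\Phi_{xx'}$ by
\begin{equation}\label{Phidef}
\bE\big[F^r_xF^{r'}_{x'};\ \eta(0)=\eta\big]=\eta!\,\Psi(\eta)\,\Phi_{xx'}(\eta-x-x')\;.
\end{equation}
Then $\Phi$ is an integral over triples $(\sigma,\gamma,\gamma')$, with the weight
\begin{equation}\label{triple}
P^r(\gamma)P^{r'}(\gamma')\,\frac{w(\sigma-\gamma)\,w(\sigma-\gamma')}{w(\sigma)}\;.
\end{equation}
When both lines are present, describe the state by their positions $z,z'$ and by $\xi=\eta-z-z'$. For $z\neq z'$, $\xi$ is a configuration, and I set $\cK_{zz'}=\cF$. For $z=z'$, the value $\xi_z=-1$ occurs as well. Through $\xi\mapsto\xi+z$, these states span a copy of $\cF_z=\ker n_z$, and I set $\cK_{zz}=\cF\oplus\cF_z$. This amounts to the convention $(-1)!=1$. On $\cF_z$, $\bH$ denotes the compression of $\bH$. Let $\cK=\bigoplus_{z,z'}\cK_{zz'}$.

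As long as $z\ne z'$, the factors in \eqref{triple} cancel, so that $\xi$ evolves with $-\bH$ and the lines move freely. This evolution is generated by $-\cL_0$, where
\[
\cL_0=\bH+2\lambda-\cA,\qquad
(\cA\phi)_{zz'}=\sum_e\big[r_e(\phi_{z-e,z'}-\phi_{zz'})+r'_e(\phi_{z,z'-e}-\phi_{zz'})\big]\;.
\]
Define $\cL_0$ by the same formula on all summands $\cF$ of $\cK$, and by $\bH+2\lambda+|r|+|r'|$ on the summands $\cF_z$. The true generator is $-\cL_0+X$, where $X$ acts only on states with $z=z'$. With $n=\eta_z=\xi_z+2$, it is read off from \eqref{triple} as follows. For $n\ge2$:
\begin{enumerate}
\item[(i)] A jump $z\to y$ that belongs to neither line has weight $(n-1)^2/n=\xi_z+1/n$ instead of $\xi_z$. The same holds, with a factor $h$, for a death at $z$.
\item[(ii)] A jump of $\gamma$ alone has weight $r_e(1-1/n)$ instead of $r_e$, and likewise for $\gamma'$.
\item[(iii)] A jump $z\to y=z+e$ may belong to both lines. It has weight $r_er'_e/n$ and changes $\xi$ to $\xi+z-y$.
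\item[(iv)] There is an additional diagonal term $V(n)-2V(n-1)+V(n-2)\in[0,U]$.
\end{enumerate}
For $n=1$ the events (i) and (ii) do not occur, (iii) is unchanged, and
\begin{enumerate}
\item[(v)] the additional diagonal term is $2d-\mu$, and a jump $y\to z$ or a birth at $z$ leads from $\cF_z$ to $\cF$, with weight $\xi_y$ or $h$.
\end{enumerate}

Before the later of the two births, \eqref{triple} is the weight for at most one line, which was integrated in \eqref{first}. A birth of one line alone contributes a factor $\lambda$, and a birth that belongs to both lines a factor $\lambda^2/h$. Therefore
\begin{equation}\label{pathsum}
\Phi=\int_0^\infty\E^{-t(\cL_0-X)}\Big(2\lambda\Psi+\frac{\lambda^2}h\Psi'\Big)\dd t,\qquad\Psi'_{zz'}(\xi)=\delta_{zz'}\Psi(\xi+z)\;.
\end{equation}
Here $\Psi\in\cK$ is the vector whose $\cF$-components all equal $\Psi$ and whose $\cF_z$-components vanish, and the exponential stands for the sum over histories, which has nonnegative terms. Note that $\|\Psi'_{zz}\|\le1$.

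Finally, let $\Phi^{\cF}_{xx'}$ be the $\cF$-component of $\Phi_{xx'}$, and $\Phi^0_{xx}$ the $\cF_x$-component of $\Phi_{xx}$. For real $\psi$,
\begin{equation}\label{pairing}
\sum_\eta\eta!\,\psi(\eta)\,\Phi_{xx'}(\eta-x-x')=\ex{a_xa_{x'}\psi,\Phi^{\cF}_{xx'}}+\delta_{xx'}\ex{a_x\psi,\Phi^0_{xx}}\;.
\end{equation}

\section{Analysis 1: The Infrared Bound}\label{IRsec}

In this section, constants and error terms may also depend on an upper bound for the rates.

\subsection{The estimate for two lines}
The operator $\cA$ acts on functions of $z-z'$ as the generator of a random walk. Let $\chi$ be the indicator function of $\{|z-z'|\le1\}$, and let $g$ be the function supported there with
\[
g(0)=\mu+2d+\sum_er_er'_e,\qquad g(e)=-r_e-r'_{-e}\;.
\]
Its sum is
\begin{equation}\label{gsum}
\hat g(0)=\mu+\sum_e(r_e-1)(r'_e-1)\;.
\end{equation}
Set
\[
G_\lambda=\int_0^\infty\E^{-2\lambda t}\,\E^{t\cA}g\,\dd t,\qquad
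\tilde G_\lambda=\int_0^\infty(1+t^{-1/2})\,\E^{-2\lambda t}\,\E^{t\cA}\chi\,\dd t\;.
\]

\begin{lemma}\label{twolines}
Let $|\Lambda|^{-1}\le\lambda\le\sqrt h/\rho$ and $\Xi=\Phi-\Psi$. Then $\|\Xi_{xx}\|\le C/\rho$, and for all $x,x'$
\[
\big\|\rho\,\Xi^{\cF}_{xx'}-G_\lambda(x-x')\Psi\big\|\le o(1)\,\tilde G_\lambda(x-x')\;,
\]
uniformly in $\lambda$ and in the rates.
\end{lemma}

\begin{proof}
Write $\|\phi\|_\pm=\|(1+\bH)^{\pm1/2}\phi\|$ on each $\cK_{zz'}$.

\emph{Step 1: $X$ is small.} Each of the terms (i)--(v) is a weighted shift from $\cK_{zz}$ to a summand $\cK_{yy'}$ with $y,y'$ within distance one of $z$ and of each other. In the orthonormal basis, the matrix elements of (i) and (v) are bounded by $Cn^{-3/2}(1+\xi_y)^{1/2}$, and those of (ii)--(iv) by $Cn^{-1/2}+U$. On the states with $n>\alpha\rho$, the first inequality of Lemma \ref{local}(a) then gives
\begin{equation}\label{formbound}
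|\ex{\phi',X\phi}|\le C\rho^{-1/2}\|\phi'\|_+\|\phi\|_+\;.
\end{equation}
Now let $\phi$ be supported in $n\le\alpha\rho$. For (i) and (v), the final state also has $\xi_z\le\alpha\rho$, so the second inequality of Lemma \ref{local}(a) absorbs the factor $(1+\xi_y)^{1/2}$ into $\|\phi'\|_+$. Hence
\begin{equation}\label{lowbound}
|\ex{\phi',X\phi}|\le C\|\phi'\|_+\|\phi\|\;.
\end{equation}
The same inequality gives $\|1(n\le\alpha\rho)\phi\|\le C\rho^{-1/2}\|\phi\|_+$ for any $\phi$. So \eqref{formbound} holds for every block of $X$ and all $\phi$.

\emph{Step 2: $X\Psi$.} I claim that
\begin{equation}\label{XPsi}
\big\|\rho\,(X\Psi)_{zz'}-g(z-z')\Psi\big\|_-\le o(1)\,\chi(z-z')\;.
\end{equation}
By \eqref{lowbound} and Lemma \ref{local}(c), the part of $\Psi$ with $\xi_z\le\alpha\rho-2$ contributes $o(1)$. The same is true in (iii) for the part with $\xi_y\le\alpha\rho$. On the remaining states, the jump in (i), the death in (i), and the terms (ii), (iii), (iv) are the operators
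\[
a_y^*a_z\frac1{n_z(n_z+2)},\quad a_z\frac h{n_z(n_z+2)},\quad\frac{-r_e}{n_z+2},\quad a_z^*a_y\frac{r_er'_e}{(n_z+2)n_y},\quad W(Un_z+U)-W(Un_z)\;.
\]
By Lemma \ref{local}(b) and the Schwarz inequality, $\|(a_y^*a_z/\rho-1)\Psi\|=o(1)$. So after multiplication by $\rho$, these operators act on $\Psi$ as the numbers $1$, $0$, $-r_e$, $r_er'_e$ and $\mu$, up to errors $o(1)$ in norm. Summing over $e$ gives \eqref{XPsi}.

\emph{Step 3: coercivity.} Since $d\ge3$ and $\lambda|\Lambda|\ge1$, the diagonal entries of $(\cE+\lambda)^{-1}$ are bounded by $C$. Hence $\|\phi_z\|^2\le C\ex{\phi,(\cE+\lambda)\phi}$ for vector-valued functions $\phi$ on $\Lambda$. All rates are at least one, so applying this at fixed $z'$ gives
\begin{equation}\label{hardy}
\sum_{|z-z'|\le1}\|\phi_{zz'}\|_+^2\le C\,{\rm Re}\,\ex{\phi,\cL_0\phi}\;.
\end{equation}
By \eqref{formbound}, $|\ex{\phi,X\phi}|\le\frac12{\rm Re}\,\ex{\phi,\cL_0\phi}$ for small $U$. Thus the form of $\cL_0-X$ is coercive.

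Restrict the histories in \eqref{pathsum}, after the later birth, to at most $j$ particles. The sum then is the Galerkin approximation to the solution of $(\cL_0-X)\Phi=2\lambda\Psi+\lambda^2h^{-1}\Psi'$. As $j\to\infty$ it converges to that solution, because finitely supported vectors are a form core. It also increases to \eqref{pathsum}. Since $\cL_0\Psi=2\lambda\Psi$,
\begin{equation}\label{Xieq}
(\cL_0-X)\,\Xi=X\Psi+\lambda^2h^{-1}\Psi'\;.
\end{equation}
The right side is supported in $|z-z'|\le1$, and each of its components has norm $\|\cdot\|_-\le C/\rho$. Pairing \eqref{Xieq} with $\Xi$ and using \eqref{hardy} gives $\sum_{|z-z'|\le1}\|\Xi_{zz'}\|_+^2\le C|\Lambda|\rho^{-2}$. By translation invariance, $\|\Xi_{zz'}\|_+\le C/\rho$ for each such pair.

\emph{Step 4.} By \eqref{formbound}, \eqref{XPsi} and \eqref{Xieq}, $\rho\cL_0\Xi=g\Psi+\phi$, where $\|\phi_{zz'}\|_-\le o(1)\chi(z-z')$. On the $\cF$-components, $\cL_0^{-1}=\int_0^\infty\E^{-2\lambda t}\E^{t\cA}\E^{-t\bH}\dd t$. The kernel of $\E^{t\cA}$ is nonnegative, $\E^{-t\bH}\Psi=\Psi$, and $\|\E^{-t\bH}\psi\|\le C(1+t^{-1/2})\|\psi\|_-$. This proves the lemma.
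\end{proof}

\subsection{Condensation}
Take $r=r'=1$. By \eqref{first}, \eqref{Phidef} and Jensen's inequality, $\Psi(\eta-x)^2\le\Psi(\eta)\Phi_{xx}(\eta-2x)$. The Schwarz inequality gives
\[
\ex{a_xa_x^*}^2=\Big(\sum_\eta\eta!\,\Psi(\eta-x)^2\Big)^2\le m\sum_\eta\eta!\,\Psi(\eta-x)\,\Phi_{xx}(\eta-2x)\;.
\]
By \eqref{pairing} with $\psi=a_x^*\Psi$ and Lemmas \ref{local}(b) and \ref{twolines}, the last sum is at most $(1+o(1))\rho^{3/2}$. The left side is $(1+o(1))\rho^2$, and $m^2\le\ex{n_0}$. Hence $m^2=(1+o(1))\rho$, and therefore
\begin{equation}\label{BEC}
\|(a_x-\sqrt\rho)\Psi\|+\|(a_x^*-\sqrt\rho)\Psi\|=o(1)\sqrt\rho\;.
\end{equation}

\subsection{Proof of Theorem \ref{IR}}
Let $\Sigma$ be a signed measure on a compact set of rates, with total mass one. Apply Jensen's inequality to $\sum_xf_\ell(x)\int F^r_x\,\Sigma(\dd r)$. By \eqref{first}, \eqref{Phidef} and \eqref{pairing},
\[
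\|a^*(f_\ell)\Psi\|^2\le\sum_{x,x'}f_\ell(x)f_\ell(x')\iint\Big[\ex{a_xa_{x'}\Psi,\Psi+\Xi^{\cF}_{xx'}}+\delta_{xx'}\ex{a_x\Psi,\Xi^0_{xx}}\Big]\Sigma(\dd r)\Sigma(\dd r')\;.
\]
The term without $\Xi$ is $\ex{a^*(f_\ell)^2}$, and
\[
\ex{p(f_\ell)^2}=\|a^*(f_\ell)\Psi\|^2-\ex{a^*(f_\ell)^2}-\tfrac12\|f_\ell\|_2^2\;.
\]
Moreover $\|a_xa_{x'}\Psi\|\le C\rho$, and $\ex{a_xa_{x'}}=(1+o(1))\rho$ by \eqref{BEC}. Since $f_\ell\ge0$ and $|G_\lambda|\le C\tilde G_\lambda$, Lemma \ref{twolines} gives
\begin{equation}\label{IR1}
\ex{p(f_\ell)^2}\le\Big\langle f_\ell,\Big(\iint G_\lambda\,\dd\Sigma\,\dd\Sigma+o(1)\iint\tilde G_\lambda\,\dd|\Sigma|\,\dd|\Sigma|\Big)*f_\ell\Big\rangle+o(1)\|f_\ell\|_2^2\;.
\end{equation}

It remains to choose $\Sigma$. Let $\phi\in C_c^\infty(\bR^d)$ be a radial probability density supported in $|v|\le b_1-1$. Set
\[
r_{\pm e_j}=b\pm v_j/2\;,
\]
where the velocity $v$ has density $\phi$ and, independently, $b$ takes the values $b_1$ and $2b_1$ with weights $2-1/b_1$ and $1/b_1-1$. All rates are then at least one, while the signed mean of $b$ equals one. By \eqref{gsum},
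\[
\hat g(0)=\mu+\tfrac12v\cdot v'+2d(b-1)(b'-1)\;,
\]
and the last term has mean zero. In Fourier space, $\E^{t\cA}$ is multiplication by
\[
\exp\big(-t(b+b')\cE(k)-\I t(v-v')\cdot\sin k\big),\qquad\sin k=(\sin k_1,\dots,\sin k_d)\;.
\]
Since $\hat g(k)$ is a polynomial in $v$ and $v'$, integration over $v,v'$ produces products of derivatives of the Schwartz function $\hat\phi$ at $t\sin k$, times a factor bounded by $C\E^{-t\cE(k)}$. So the Fourier transforms of both double integrals in \eqref{IR1} are bounded by $C/|k|$, uniformly in $\lambda$. Let $L\to\infty$, then $\lambda\to0$, then $h\to0$. This gives
\begin{equation}\label{IR2}
\int|\hat f_\ell|^2\,\dd S^p\le\int|\hat f_\ell(k)|^2\Big(\cG(k)+\frac{o(1)}{|k|}\Big)\dk\;,
\end{equation}
where $|\cG(k)|\le C/|k|$. Substituting $t=\tau/|k|$, dominated convergence and Plancherel's formula give
\[
\lim_{k\to0}|k|\,\cG(k)=\int_0^\infty\Big(\mu|\hat\phi|^2+\tfrac12|\nabla\hat\phi|^2\Big)(\tau e_1)\,\dd\tau=\frac\pi2\int_\bR(c^2+u^2)\,\phi_1(u)^2\,\dd u\;,
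\]
where $\phi_1$ is the density of $v_1$. The Cauchy density with Fourier transform $\E^{-c|\cdot|}$ has $\phi_1(u)=c/(\pi(c^2+u^2))$, for which the right side equals $c/2$. Let $\phi$ be this density, cut off smoothly at a large radius and normalized. Then $\phi_1$ exceeds the Cauchy marginal at most by a factor close to one, so the limit is at most $(1+\delta/2)c/2$. All of this is uniform in $\mu\in I$. Since $\mu|k|/E(k)\to c/2$ as $k\to0$, the theorem follows from \eqref{IR2}. \qed

\section{Analysis 2: The Velocity Bound}\label{velsec}

\subsection{The light cone}
Let $R^A_0$ be Bogoliubov's response, $\hat R_0^A(t,k)=M^A(k)\cos(E(k)t)$. The symbol $a^\#$ stands for $a$ or $a^*$.

\begin{lemma}\label{cone}
There is $v_0\geq1$, independent of $U$, $h$ and $L$, such that for $A\in\{q,p\}$
\[
\|[a^\#_x(t),A_0]\|+|R^A(t,x)|\le C\E^{v_0|t|-2|x|},\qquad
|R^A(t,x)-R^A_0(t,x)|\le o(1)\,\E^{v_0|t|-2|x|}\;.
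\]
\end{lemma}

\begin{proof}
Write $W=W_\infty-\varphi$ on $[0,\infty)$, with $\varphi\in C_c^\infty(\bR)$. By the Helffer--Sj\"ostrand formula \cite[Section 2.2]{Dav}, $\varphi(u)=\int(\zeta-u)^{-1}\varrho(\dd\zeta)$, where $\varrho$ is a complex measure of bounded support in $\mathbb C$ with $\int|{\rm Im}\,\zeta|^{-j}\dd|\varrho|<\infty$ for all $j$. Drop the site index and set $T=(\zeta-Un)^{-1}$. For an operator $Y$, $[T,Y]=UT\big(a^*[a,Y]+[a^*,Y]a\big)T$, hence
\begin{equation}\label{HS}
[W(Un)a,Y]=W_\infty[a,Y]-\int\Big(T[a,Y]+UTa^*[a,Y]Ta+UT[a^*,Y]aTa\Big)\varrho(\dd\zeta)\;.
\end{equation}
The norms of $T$, $\sqrt U\,Ta^\#$ and $UaTa$ are at most $C/|{\rm Im}\,\zeta|$. So the norm of \eqref{HS} is at most $C\max_\#\|[a^\#,Y]\|$. This holds equally for the operators at time $t$. By \eqref{eom}, $\beta_x(t)=\max_\#\|[a_x^\#(t),Y]\|$ therefore satisfies, for $t\geq0$,
\[
\beta_x(t)\le\beta_x(0)+C\int_0^t\sum_{|y-x|\le1}\beta_y(t')\,\dd t'\;,
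\]
and similarly for $t<0$. Take first $Y=(\E^{\I\tau A_0}-1)/\I\tau$. Then $\beta_x(t)$ is finite a priori, since $a_x(t)$ differs from a linear expression in the fields by a bounded operator. Gronwall's inequality and the limit $\tau\to0$ give the bound on the commutator. The bound on $R^A$ follows from \eqref{eom}.

Now take the expectation of \eqref{HS} with $Y=A_0$. The factors to the left and right of the commutators act directly on $\Psi$, which is stationary. By \eqref{BEC} and Lemma \ref{local}(b), one may replace $\sqrt Ua^\#$ by $\sqrt\mu$ and $T$ by $(\zeta-\mu)^{-1}$ in these factors, with a total error $o(1)\beta_x(t)$. Since $W(\mu)=\mu$ and $W'(\mu)=1$, the result is $2\mu\ex{[a,Y]}+\mu\ex{[a^*,Y]}$. Thus $\ex{[q_x(t),A_0]}$ and $\ex{[p_x(t),A_0]}$ solve the linear equations
\[
\dot q=\cE p,\qquad\dot p=-(\cE+2\mu)q\;,
\]
up to a source bounded by $o(1)\E^{v_0|t|-2|x|}$. The solution without source gives $R_0^A$. Duhamel's formula, with a larger $v_0$, completes the proof.
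\end{proof}

From now on write $R=R^p$ and $\nu_k=\nu_k^p$. The lemma at $t=0$ gives
\begin{equation}\label{mass}
\nu^A_k(\bR_+)=M^A(k)+o(1)\;.
\end{equation}
By positive definiteness, $|R(t,x)|\le C$, and $|\hat R(t,k)|\le C$ for real $k$. By the lemma, $\hat R(t,k)$ is analytic and bounded by $C\E^{v_0|t|}$ for $|{\rm Im}\,k|\le1$. The three-lines theorem, and then Cauchy's estimate, give
\begin{equation}\label{tube}
|\hat R(t,k)|\le C\E^{v_0|t||{\rm Im}\,k|}\quad(|{\rm Im}\,k|\le1),\qquad
|\nabla_k\hat R(t,k)|\le C(1+|t|)\quad(k\text{ real})\;.
\end{equation}

\subsection{The weight at zero frequency}
Let $e_0(\mu)=\lim_{h\to0}\lim_{L\to\infty}E_0/|\Lambda|$. This limit exists by the usual subadditivity argument, the boundary terms being controlled by Lemma \ref{local}(a). It is concave in $\mu$, so it has a second-order Taylor expansion at almost every $\mu$. There, $\kappa(\mu)=-e_0''(\mu)$ is the compressibility.

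\begin{lemma}\label{atom}
If $\kappa(\mu)$ exists, then $\kappa(\mu)\,\nu_0(\{0\})\ge2m^2$ in every ground state of the infinite system. There are sets $I_U$ with $|I\setminus I_U|=o(1)$ on which $\nu_0(\{0\})\ge2\mu-o(1)$.
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty(\bR)$ be real with $\int\phi=1$, and $P=\sum_yp_y$. In finite volume, drive $\Psi$ with the Hamiltonian $H+s\phi(t)P$. Let $\cU(t)$ be the propagator from a time $t_0$ before the support of $\phi$, and $\ex\cdot_t$ the expectation in $\cU(t)\Psi$. In this paragraph and the next, $U$ and $\phi$ are fixed, and error terms refer to $s\to0$, uniformly in $L$ and $h$. Duhamel's formula is
\[
\cU(t)^*Y\cU(t)-Y(t-t_0)=s\int_{t_0}^t\phi(t')\,\cU(t')^*\,\I[P,Y(t-t')]\,\cU(t')\,\dd t'\;.
\]
By Lemma \ref{cone}, the right side has norm $O(s)$ if $Y$ is a field operator at a bounded time. Hence $\ex{q_0}_t=\sqrt2m+O(s)$, and $\ex{[p_y,p_0(\tau)]}_t=\ex{[p_y,p_0(\tau)]}+O(s)$. Insert the latter into Duhamel's formula for $Y=p_0$. The sum over $y$ is dominated by Lemma \ref{cone}, so
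\[
\ex{p_0}_t=-s\int_{t_0}^t\phi(t')\int_0^{t-t'}\hat R(\tau,0)\,\dd\tau\,\dd t'+o(s)\;.
\]
The energy gained per site is
\[
s\int\phi'(t)\ex{p_0}_t\,\dd t=\tfrac12s^2J+o(s^2),\qquad J=\int|\hat\phi(\omega)|^2\nu_0(\dd\omega)\;.
\]
Since $\I[H+s\phi P,N]=\sum_x(s\phi\,q_x+\sqrt2hp_x)$, the density changes by $\sqrt2ms+O(s^2)+O(hs)$.

Use the final state as a trial state at chemical potential $\mu+us$, with $u\in\bR$, and take the limits $L\to\infty$, $h\to0$. This gives
\[
e_0(\mu+us)\le e_0(\mu)-us\ex{n_0}+\tfrac12s^2J-\sqrt2mus^2+o(s^2)\;.
\]
Comparison with the Taylor expansion of $e_0$ shows that $\ex{n_0}=-e_0'(\mu)$ and that $\kappa u^2-2\sqrt2mu+J\ge0$ for all $u$. Hence $\kappa J\ge2m^2$. Replacing $\phi$ by $\phi(\cdot/T)/T$ and letting $T\to\infty$ proves the first claim.

By \eqref{mass} and Theorem \ref{IR}, it follows that $U\kappa\ge1-o(1)$ almost everywhere. On the other hand, $-Ue_0'(\mu)=\mu+o(1)$ by Lemma \ref{local}(b), so $\int_IU\kappa\,\dd\mu\le|I|+o(1)$. Therefore $\delta_U=\int_I(U\kappa-1)_+\,\dd\mu=o(1)$. Let $I_U$ be the set where $\kappa$ exists and $U\kappa\le1+\sqrt{\delta_U}$. Its complement has measure at most $\sqrt{\delta_U}$, and on $I_U$ one has $2m^2/\kappa\ge2\mu-o(1)$.
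\end{proof}

\subsection{Tilted planes; proof of Theorem \ref{vel}}
Let $s_0=1/(4v_0)$, $0<|k|\le s\le s_0$ and $\hat k=k/|k|$. Define
\[
Q(t)=\sum_xR(t+s\,\hat k\cdot x,\,x)\;.
\]
The sum converges absolutely by Lemma \ref{cone}. The shear $(t,x)\mapsto(t+s\,\hat k\cdot x,x)$ is an automorphism of the group $\bR\times\bZ^d$, so it preserves positive definiteness. Summation over $x$ does too. Hence $Q(t)\le Q(0)$ for all $t$.

By Lemma \ref{cone}, $R$ may be replaced by $R_0^p$ in $Q(0)$, with an error $o(1)$. The function $R^p_0$ is even in $t$, and
\[
\partial_t^2\hat R^p_0(0,k')=-M^p(k')E(k')^2=-2\mu c^2|k'|^2+O(|k'|^4)\;.
\]
Taylor expansion in $s$ therefore gives
\begin{equation}\label{Qbound}
Q(t)\le Q(0)\le2\mu(1+c^2s^2)+Cs^4+o(1)\;.
\end{equation}

Set $z=|k|/s\le1$ and
\[
\Gamma(\zeta)=z\int_0^\infty\E^{-zt}\,\hat R(t,\zeta z\hat k)\,\dd t\;.
\]
By \eqref{tube}, $\Gamma$ is analytic and bounded by $C$ in the disk $|\zeta|\le2s_0$. By reflection symmetry it is even. Thus, uniformly in $z$,
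\begin{equation}\label{three}
\Gamma(s)\ge2\Gamma(0)-\Gamma(\I s)-Cs^4\;.
\end{equation}
By \eqref{nudef} and Lemma \ref{atom},
\[
\Gamma(s)=\int\frac{|k|^2}{|k|^2+s^2\omega^2}\,\nu_k(\dd\omega),\qquad\Gamma(0)\ge\nu_0(\{0\})\ge2\mu-o(1)\;.
\]
At the imaginary point, the substitution $\tau=t-s\,\hat k\cdot x$ gives
\[
\Gamma(\I s)=z\sum_x\int_{-s\hat k\cdot x}^\infty\E^{-z\tau}R(\tau+s\,\hat k\cdot x,x)\,\dd\tau\;.
\]
This converges absolutely, because $|R(t,x)|\le C\min(1,\E^{v_0|t|-2|x|})$. Replacing the lower limits of integration by zero changes it by at most
\[
Cz\sum_x|x|\,\E^{(zs+v_0s-2)|x|}\le Cz\;.
\]
Hence $\Gamma(\I s)\le z\int_0^\infty\E^{-z\tau}Q(\tau)\dd\tau+Cz\le Q(0)+Cz$. Insert this and \eqref{Qbound} into \eqref{three}, and subtract the result from \eqref{mass}:
\[
s^2\int\frac{\omega^2}{|k|^2+s^2\omega^2}\,\nu_k(\dd\omega)=\nu_k(\bR_+)-\Gamma(s)\le2\mu c^2s^2+C(s^4+z)+o(1)\;.
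\]
This is the assertion. \qed

\section{Analysis 3: The Dispersion Relation}\label{finalsec}

\subsection{Proof of Theorem \ref{main}}
The second bound in \eqref{mainbound} is \eqref{mass}. Denote the integral in the first bound by $\cD^A(k)$, and write $\theta=\omega/E(k)$. The identity
\[
\Big(\frac{\theta^2-1}{\theta^2+1}\Big)^2=1-2\int_0^\infty(1-\tau)\,\E^{-\tau}\cos(\theta\tau)\,\dd\tau
\]
gives, with $E=E(k)$,
\begin{equation}\label{Drep}
\cD^A(k)=\hat R^A(0,k)-2E\int_0^\infty(1-Et)\,\E^{-Et}\,\hat R^A(t,k)\,\dd t\;.
\end{equation}
The right side vanishes if $R^A$ is replaced by $R^A_0$. By Lemma \ref{cone} and dominated convergence, $\cD^A(k)=o(1)$ on $|k|\ge k_1$, for any fixed $k_1>0$. Moreover $\cD^q(k)\le|k|^2+o(1)$ by \eqref{mass}. It remains to bound $\cD^p(k)$ for small $k$.

Fix a small $\delta>0$, let $U$ be small depending on $\delta$, and let $\mu\in I_U$. For $|k|\le s$, the integrand in Theorem \ref{vel} is at least $(1-Cs^2)\,c^2\min(\theta^2,4)$. The choice $s^2=\delta$ gives
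\begin{equation}\label{up}
\int\min(\theta^2,4)\,\nu_k(\dd\omega)\le2\mu+C\delta\qquad\text{for }0<|k|\le\delta^{5/2}\;.
\end{equation}
Let $\pi_\ell$ be the probability measure proportional to $|\hat f_\ell(k)|^2\dd k/E(k)$. By \eqref{nudef} and Theorem \ref{IR}, for $\ell\ge\ell_0$,
\begin{equation}\label{down}
\int\pi_\ell(\dd k)\int\theta^{-1}\,\nu_k(\dd\omega)\le2\mu(1+\delta)\;.
\end{equation}
Increase $\ell_0$ so that $\pi_\ell(|k|>\delta^{5/2})\le\delta$. For all $\theta>0$,
\[
\Big(\frac{\theta^2-1}{\theta^2+1}\Big)^2\le\min(\theta^2,4)+\frac2\theta-3\;.
\]
Indeed, the right side equals $(\theta-1)^2(\theta+2)/\theta$ for $\theta\le2$, and is at least one for $\theta\ge2$. Combining this with \eqref{up}, \eqref{down} and $\nu_k(\bR_+)\ge2\mu-\delta$ gives
\begin{equation}\label{avg}
\int\cD^p(k)\,\pi_\ell(\dd k)\le C\delta\qquad\text{for all }\ell\ge\ell_0\;.
\end{equation}

There is $c_1>0$, depending only on $f$, such that $|\hat f_\ell|\ge\frac12$ on the ball $|k|\le c_1/\ell$. On this ball, $\pi_\ell$ has density at least $\ell^d/C$. By \eqref{Drep} and \eqref{tube}, $|\nabla\cD^p(k)|\le C/|k|$. Given $k$ with $0<|k|\le c_1/2\ell_0$, take $\ell=c_1/2|k|$. Then $\cD^p\ge\cD^p(k)/2$ on a ball around $k$ of radius $\cD^p(k)|k|/C$, so \eqref{avg} implies $\cD^p(k)^{d+1}\le C\delta$. Now choose first $\delta$, then $k_1\le c_1/2\ell_0$, and finally $U_0$ small enough. \qed

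\subsection{Proof of Theorem \ref{unweighted}}
Let $\cW=\{(\omega,k):|\omega-E(k)|<\veps E(k)\}$, and let $\delta>0$. By \eqref{nudef} and Theorem \ref{main} with a sufficiently small error, the $k$-marginal of the restriction of $S^p$ to $\cW$ lies between $(1-\delta)S_0$ and $(1+\delta)S_0$. Since $M^p\ge2\mu$, it follows that $\int_\cW|\hat f_\ell|^2\dd S^p\ge(1-\delta)\cN_\ell$. By Theorem \ref{IR}, the integral over the complement of $\cW$ is at most $2\delta\cN_\ell$ for $\ell\ge\ell_0$. Take $\ell=c_1/\varkappa$. Then $|\hat f_\ell|\ge\frac12$ on $B$ and $\cN_\ell\le CS_0(B)$, so
\[
S^p\big((\bR_+\times B)\setminus\cW\big)\le C\delta\,S_0(B)\;.
\]
Both assertions follow for small $\delta$. \qed

\section{Conclusion and Outlook}

In the ground state of \eqref{Ham}, the spectral weight follows Bogoliubov's dispersion relation down to $k=0$. In the random-walk picture, the linear spectrum results from a balance between the two terms in \eqref{gsum}. When two added lines meet, they pay for their repulsion, and also for moving in the same direction. The first cost favours a wide distribution of velocities, the second a narrow one. The Cauchy distribution of width $c$ minimizes the sum.

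Several questions remain open. The cutoff in the interaction is essential only in Lemma \ref{cone}: for the unmodified Bose--Hubbard model, the known light cones (see \cite{LeRu}) are not strong enough for the sum over a tilted plane. The exceptional chemical potentials are those at which an anomalously large compressibility could not be ruled out; presumably there are none. At fixed $U$, the relative width of the phonon peak is shown to be small, but not to vanish as $k\to0$. Finally, Landau's criterion, in the form conjectured in \cite{CDZ}, requires the complete absence of spectrum below a cone, and is not proven here.

\appendix

\section{Local Estimates}\label{localapp}

This appendix contains the proof of Lemma \ref{local}. For a density matrix of finite energy, let $\mathsf e$ be the expectation of $\bH$ and $N_x$ that of $n_x$. To \emph{empty} a site means to trace it out and replace it by the vacuum.

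\subsection{Large occupation}
Emptying $x$ cannot lead to an energy below $E_0$. Since $V(n)\ge Kn-C\rho$, this gives
\[
(K+2d-\mu)N_x-2\sum_{y\sim x}\sqrt{N_xN_y}-2\sqrt{N_x}\le\mathsf e+C\rho\;.
\]
Apply this at a site where $N_x$ is maximal. Because $K>\mu_2+2d$, it follows that $N_x\le C(\rho+\mathsf e)$ for all $x$. This is the first inequality in (a).

For a real function $\psi$ of $n_z$ one has
\begin{equation}\label{IMS}
\psi\bH\psi=\tfrac12(\psi^2\bH+\bH\psi^2)+\tfrac12[\psi,[H,\psi]]\;.
\end{equation}
Only the terms of $H$ that change $n_z$ contribute to the double commutator, each multiplied by the square of an increment of $\psi$. For $\psi=n_z^j$, H\"older's inequality and translation invariance give $\ex{\psi\bH\psi}\le C_j\ex{(1+n_z)^{2j-1}}$. With the first inequality in (a),
\[
\ex{n_z^{2j+1}}\le C\rho\ex{n_z^{2j}}+C_j\ex{(1+n_z)^{2j-1}}\;.
\]
Hence $\ex{n_z^j}\le C_j\rho^j$ for all $j$.

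\subsection{Concentration}
Since $V(n)\le\frac U2n(n-1)$, the coherent state with amplitude $\sqrt\rho$ has energy at most $-\mu^2/2U$ per site. On the other hand, $V(n)\ge U^{-1}\int_0^{Un}W-W_\infty$. Therefore, for $y\sim z$,
\[
\|(a_y-a_z)\Psi\|^2+U^{-1}\Big\langle\int_\mu^{Un_z}(W(u)-\mu)\,\dd u\Big\rangle\le C\sqrt\rho\;.
\]
The inner integral is nonnegative, and bounded away from zero unless $Un_z$ is close to $\mu$. Together with the moment bounds, this proves (b).

\subsection{Small occupation}
Consider a density matrix with nonnegative entries in the occupation basis, and suppose that $\mathsf e\le\beta\rho$ and $N_z\le\beta\rho$, where $\beta\le1$. Then $N_x\le C\rho$ for all $x$. I show that this is impossible for small $\beta$.

Emptying $z$ costs at most $C\sqrt\beta\rho$ and keeps the entries nonnegative. Next, rotate the modes $z$ and $y\sim z$ into each other. In normal-ordered expressions, this replaces $a_z$ by $ta_y$ and $a_y$ by $\sqrt{1-t^2}\,a_y$, with $0<t\le1$. The expectation of $V(n_y)$ decreases, and that of $V(n_z)$ is at most $W_\infty t^2N_y$. The terms of first order in $t$ are nonpositive, since the entries are nonnegative, and one of them is $-2tN_y$. Hence
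\[
0\le C\sqrt\beta\rho-2tN_y+Ct^2\rho\;,
\]
and the choice $t=\beta^{1/4}$ gives $N_y\le C\beta^{1/4}\rho$.

By iteration, $N_x/\rho\to0$ as $\beta\to0$, for all $x$ in a fixed cube around $z$. Choose the cube so large that the lowest Dirichlet eigenvalue of $\cE$ in it is at most $\mu_1/2$, and let $\varphi\ge0$ be the normalized eigenfunction. Emptying the cube costs an arbitrarily small multiple of $\rho$ if $\beta$ is small. Filling it with the coherent state of amplitude $\sqrt{\rho/2}\,\varphi$ then changes the energy by at most $-\mu\rho/4+\mu\rho/8$, because the hopping across the boundary and the term with $h$ are nonpositive. For small $\beta$ the resulting energy is below $E_0$, which is a contradiction.

Taking the absolute value of the coefficients of a vector does not increase its energy. So there is $\alpha\in(0,\frac12)$ such that
\begin{equation}\label{gap}
\bH\ge2\alpha\rho\quad\text{on the subspace }n_z\le2\alpha\rho\;.
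\end{equation}
Let $\chi_1,\chi_2$ be smooth functions of $n_z/\rho$ with $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ on $[0,\alpha]$ and $\chi_1=0$ on $[2\alpha,\infty)$. By the first inequality in (a), \eqref{gap} and \eqref{IMS},
\[
(\rho+n_y)\chi_1^2\le C\sum_{i}\chi_i\bH\chi_i\le C\bH+C\rho^{-2}\Big(1+\sum_{|x-z|\le1}n_x\Big)\le C(1+\bH)\;.
\]
This is the second inequality in (a). In the ground state, \eqref{gap}, \eqref{IMS} and the Schwarz inequality give
\[
2\alpha\rho\,\|\chi_1\Psi\|^2\le\tfrac12\ex{[\chi_1,[H,\chi_1]]}\le C\rho^{-1}\,\|1(n_z\le2\alpha\rho+1)\Psi\|\;.
\]
The last norm is $o(1)$ by (b). This proves (c).

\end{document}
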